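\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T^3}
\newcommand{\Id}{\mathbb I}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bq}{\mathbf q}
\newcommand{\ba}{\mathbf a}
\newcommand{\bff}{\mathbf f}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bV}{\mathbf V}
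\newcommand{\bU}{\mathbf U}
\newcommand{\BB}{\mathbb B}
\newcommand{\FF}{\mathbb F}
\newcommand{\RR}{\mathfrak R}
\newcommand{\E}{\mathscr E}
\newcommand{\Ds}{\mathscr D}
\newcommand{\K}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Transport noise and the exponent $9/8$]{Compressible fluids with transport noise above and below the adiabatic exponent $9/8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the isentropic compressible Navier--Stokes system on the three-dimensional torus, with space-dependent transport noise in both equations. Dissipative martingale solutions were known to exist for $\gamma>3/2$. We obtain them for all finite energy data when $\gamma>9/8$. The proof rests on a pathwise bound for the momentum, which extends a deterministic estimate of Liu and Zhang to coefficients that are only H\"older continuous in time. We also show that the exponent $9/8$ in this bound cannot be lowered. For $1<\gamma<9/8$ and constant or vanishing noise, convex integration yields infinitely many global dissipative solutions for a dense set of data. It also yields global solutions in the energy class for all smooth positive data, if the energy is allowed to jump at the initial time.
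\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a viscous gas on the torus $\T=\R^3/\mathbb Z^3$ whose mass and momentum are advected by a random velocity field. The density $\vr$ and the velocity $\bu$ satisfy
\begin{align}
\mathrm d\vr+\Div(\vr\bu)\dd t&=\sum_{k=1}^K\Div(\vr\bQ_k)\circ\mathrm dW_k,\label{1.1}\\
\mathrm d(\vr\bu)+\big[\Div(\vr\bu\otimes\bu)+\nabla p(\vr)-\Div\mathbb S(\nabla\bu)\big]\dd t&=\sum_{k=1}^K\Div(\vr\bu\otimes\bQ_k)\circ\mathrm dW_k.\label{1.2}
\end{align}
The $\bQ_k=\bQ_k(x)$ are smooth solenoidal vector fields, the $W_k$ are independent Wiener processes, and
\[
p(\vr)=a\vr^\gamma,\qquad \mathbb S(\nabla\bu)=\mu(\nabla\bu+\nabla\bu^\top)+\lambda\Div\bu\,\Id,\qquad a,\mu,\lambda>0,\quad\gamma>1 .
\]
We ask how small $\gamma$ may be in a global existence theory for large data.

Without noise, weak solutions were constructed by Lions \cite{Lions} for $\gamma\ge9/5$ and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} for $\gamma>3/2$. For smaller exponents, which include the value $7/5$ of air, the energy bounds do not prevent concentration of $\vr\bu\otimes\bu$. In two dimensions even $\gamma=1$ can be reached \cite{PW,Yu}. In three dimensions the barrier was passed only very recently. Starting from Serre's compensated integrability \cite{Se}, Hong, Peng and Zhu \cite{HPZ} obtained $\gamma>4/3$ on the torus. Liu and Zhang \cite{LZ} then obtained $\gamma>9/8$ on $\R^3$. They showed that a bound for the momentum in $L^2_tH_x^{-1+s}$, $s>0$, gives compactness for every $\gamma>1$, and they proved such a bound for $\gamma>9/8$. It is natural to ask whether the bound holds for all $\gamma>1$.

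\subsubsection*{Transport noise}
Noise of the above type models the action of unresolved scales, see Holm \cite{Ho}. For constant $\bQ_k$, the system \eqref{1.1}--\eqref{1.2} was solved by Breit, Feireisl, Hofmanov\'a and Zatorska \cite{BFHZ}. Space-dependent fields were treated by Breit, Feireisl, Hofmanov\'a and Mucha \cite{BFHM}, whose work is our starting point. Both results need $\gamma>3/2$. In \cite{BFHM} the noise is removed by composing with its flow. The resulting equations have random coefficients of class $C^\alpha$ in time, $\alpha<1/2$, which are then frozen on short time intervals.

\subsubsection*{The range $\gamma>9/8$}
Our first result, Theorem~\ref{thm:main}, gives the conclusion of \cite[Theorem~2.5]{BFHM} for all $\gamma>9/8$, with no further assumption on the noise or the data. The main step is a pathwise version of the momentum bound, Theorem~\ref{thm:est}. Its strategy is that of \cite{LZ}: a determinant estimate for a projection of the stress tensor is combined with the time regularity supplied by the momentum equation. Determinant estimates come from convex test functions, and they depend on the symmetry and positivity of the momentum flux. The flow transformation destroys both properties. Freezing the coefficients does not restore them, because the error is multiplied by an arbitrarily large Hessian. We instead split the test function into dyadic pieces and smooth the coefficients in time, for each piece at its own length scale. All errors are then controlled by the square root of the positive term, up to an arbitrarily small loss of derivatives (Lemma~\ref{lem:convex}).

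\subsubsection*{The range $1<\gamma<9/8$}
Our second result, Theorem~\ref{thm:flex} with Corollary~\ref{cor}, shows that the momentum bound is false for every $\gamma\in(1,9/8)$, already without noise. Limits of dissipative solutions need not even solve the momentum equation. This flexibility gives global solutions in a range where, to our knowledge, none were known for general large data. It also gives non-uniqueness among renormalised solutions that satisfy the energy inequality. The non-uniqueness theorem of Huang and Zhou \cite{HZ} for the same viscosity law concerns distributional solutions on which no energy inequality is imposed.

The threshold has a simple explanation. A droplet of mass $U^{-2}$, radius $U^{-2}$ and speed $U\gg1$ has kinetic energy and dissipation of order one. Holding it together against its own pressure takes a force $U^{4(\gamma-1)}$. Suppose that a stress of unit integral is moved through the $d^{-3}$ cubes of side $d$, one after the other. It then supplies the force $1/d$ during a time $d^3$, in which a droplet of speed $U=d^{-2}$ can cross the cube. This is enough when $8(\gamma-1)<1$. To move the stress in this way while conserving momentum, we use a hierarchy of heavier droplets. Subsolutions and the Baire argument are taken from De Lellis and Sz\'ekelyhidi \cite{DS}. Existence at the price of an initial energy jump goes back to Wiedemann \cite{Wi}, for the Euler equations. Concentrated densities carried by Sobolev fields appear in \cite{MS,BCK}.

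We do not settle the whole range $\gamma>1$. The value $\gamma=9/8$ is not covered. For $\gamma<9/8$ we treat only constant $\bQ_k$, and we obtain the energy inequality from time zero only for a dense set of data.

Section~\ref{s:2} contains the definitions and the statements. The momentum bound is proved in Section~\ref{s:3}, and the existence theorem in Section~\ref{s:4}. Section~\ref{s:5} constructs the droplets, and Section~\ref{s:6} carries out the convex integration.

\section{Problem formulation and main results}\label{s:2}

\subsection{The concept of solution}
Fix $T>0$ and put $\mathcal X=L^\gamma(\T)\times L^{\frac{2\gamma}{\gamma+1}}(\T;\R^3)$. The energy and the dissipation are
\[
\E=\int_{\T}\Big(\frac12\vr|\bu|^2+\frac{p(\vr)}{\gamma-1}\Big)\dd x,\qquad \Ds=\int_{\T}\mathbb S(\nabla\bu):\nabla\bu\dd x .
\]
By \emph{finite energy data} we mean a deterministic pair $(\vr_0,\bq_0)\in\mathcal X$ with $\vr_0\ge0$, $\bq_0=0$ on $\{\vr_0=0\}$ and $|\bq_0|^2/\vr_0\in L^1$. Its energy is denoted by $\E_0$. The symbols $\int$ and $\iint$ without limits stand for integrals over space and over space-time. Inequalities between symmetric matrices refer to the quadratic forms. We use the notion of solution from \cite{BFHM}.

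\begin{Definition}\label{def:mart}
A \emph{dissipative martingale solution} to \eqref{1.1}--\eqref{1.2} consists of a stochastic basis with a complete right-continuous filtration $(\mathfrak F_t)$, an $(\mathfrak F_t)$-Wiener process $W$, and an adapted pair $(\vr,\bu)$ such that almost surely:
\begin{enumerate}[(a)]
\item $\vr\ge0$, $(\vr,\vr\bu)\in C_{\rm weak}([0,T];\mathcal X)$, $\bu\in L^2(0,T;H^1)$ and $(\vr,\vr\bu)(0)=(\vr_0,\bq_0)$;
\item equations \eqref{1.1}--\eqref{1.2}, written in It\^o form, hold against smooth functions of $x$;
\item for all non-negative $\zeta\in C_c^\infty([0,T))$,
\begin{equation}\label{energy}
-\int_0^T\zeta'\E\dd t+\int_0^T\zeta\Ds\dd t\le\zeta(0)\E_0 .
\end{equation}
\end{enumerate}
Here $\bu$ is adapted as a random distribution, see \cite[Chapter~2]{BFH}.
\end{Definition}

\subsection{Flow transformation}
We call \emph{flow} a family $\varphi(t)$ of smooth volume preserving diffeomorphisms of $\T$ which belongs to $C^\alpha([0,T];C^2)$ for all $\alpha<1/2$. By \cite{Ku}, almost every path of the solution to
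\begin{equation}\label{sde}
\mathrm d\varphi=-\sum_k\bQ_k(\varphi)\circ\mathrm dW_k,\qquad\varphi(0)=\mathrm{id},
\end{equation}
is a flow. With the convention $(\nabla\bv)_{ij}=\partial_jv_i$, set
\[
A=(\nabla\varphi)^{-1},\qquad\eta=\vr\circ\varphi,\qquad\bv=\bu\circ\varphi,\qquad\bfm=\eta\bv,\qquad\bw=A\bv .
\]
Then $\det A=1$ and $\Div A^\top=0$. The equations become
\begin{align}
\partial_t\eta+\Div(\eta\bw)&=0,\label{cont}\\
\partial_t\bfm+\Div\big(\bfm\otimes\bw+(P\Id-S)A^\top\big)&=0,\label{mom}
\end{align}
where $P=p(\eta)$ and $S=\mathbb S(\nabla\bv A)$. The energy keeps its form, and $\Ds=\int S:(\nabla\bv A)$.

\begin{Definition}\label{def:path}
Let $\varphi$ be a flow. A pair $(\eta,\bv)$ is a \emph{weak solution} if it has the properties in Definition~\ref{def:mart}(a), if $\E\in L^\infty(0,T)$, and if \eqref{cont}, \eqref{mom} and
\begin{equation}\label{ren}
\partial_tb(\eta)+\Div(b(\eta)\bw)=\big(b(\eta)-\eta b'(\eta)\big)\Div\bw,\qquad b(\eta)|_{t=0}=b(\vr_0),
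\end{equation}
hold in distributions, for all $b\in C^1([0,\infty))$ with compactly supported derivative. It is \emph{dissipative} if it also satisfies \eqref{energy}.
\end{Definition}

Let $\varphi$ solve \eqref{sde}, and let $(\eta,\bv)$ be adapted and almost surely a dissipative weak solution. Then $(\eta,\bv)\circ\varphi^{-1}$ is a dissipative martingale solution, by \cite[Lemma~2.4]{BFHM}.

\subsection{Main results}

\begin{Theorem}\label{thm:main}
Let $\gamma>9/8$ and let $\bQ_1,\dots,\bQ_K\in C^\infty(\T;\R^3)$ be solenoidal. For all finite energy data, \eqref{1.1}--\eqref{1.2} has a dissipative martingale solution. It satisfies the renormalised equation \eqref{ren} almost surely.
\end{Theorem}

This is a consequence of the following deterministic estimate.

\begin{Theorem}\label{thm:est}
Let $\gamma>9/8$. There are $\alpha\in(0,\frac12)$ and $s\in(0,1)$, depending only on $\gamma$, with the following property. Let $\varphi$ be a flow. Let $\eta\ge0$, $\bv$, a function $P\ge p(\eta)$ and a matrix field $S$ satisfy \eqref{cont}--\eqref{mom} in $\mathcal D'((0,T)\times\T)$, and suppose that
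\[
\|\nabla\varphi\|_{C^\alpha([0,T];C^1)}+\big\|\eta|\bv|^2+P\big\|_{L^\infty(0,T;L^1)}+\|S\|_{L^2((0,T)\times\T)}\le L .
\]
Then
\begin{equation}\label{est}
\|\eta\bv\|_{L^2(0,T;H^{-1+s})}\le C(L,T,a,\gamma).
\end{equation}
\end{Theorem}

If the $\bQ_k$ are constant, possibly zero, then $A=\Id$ and \eqref{cont}--\eqref{mom} is the deterministic Navier--Stokes system. Each of its dissipative weak solutions gives a dissipative martingale solution, on any stochastic basis.

\begin{Theorem}\label{thm:flex}
Let $1<\gamma<9/8$ and $A=\Id$. Let $(\bar\eta,\bar\bv)$ be a smooth solution of \eqref{cont} on $[0,T]\times\T$ such that $\bar\eta>0$ and $\int\bar\eta\bar\bv$ is constant in time. For every sufficiently large $\Lambda$ there is a sequence of weak solutions which converges to $(\bar\eta,\bar\bv)$ in $C([0,T];L^\gamma\times H^1)$, agrees with $(\bar\eta,\bar\bv)$ at $t=0$ and $t=T$, and satisfies
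\begin{equation}\label{eneq}
\E(t)+\int_0^t\Ds=\Lambda\qquad\text{for a.a. }t\in(0,T).
\end{equation}
\end{Theorem}

\begin{Corollary}\label{cor}
Let $1<\gamma<9/8$ and let the $\bQ_k$ be constant.
\begin{enumerate}[{\rm(a)}]
\item All smooth data with $\vr_0>0$ admit infinitely many weak solutions such that $\E'+\Ds=0$ in $\mathcal D'(0,T)$.
\item The data which admit infinitely many dissipative weak solutions on $[0,T]$ are dense, for the norm of $\mathcal X$, among all finite energy data.
\item Every pair $(\bar\eta,\bar\bv)$ as in Theorem~\ref{thm:flex} is the limit in $C([0,T];L^\gamma\times H^1)$ of dissipative weak solutions with bounded initial energies. In particular, \eqref{est} fails for dissipative weak solutions, for every $s>0$.
\end{enumerate}
\end{Corollary}

\begin{Remark}
The solutions in (a) attain their data strongly in $\mathcal X$, but their energy jumps from $\E_0$ to $\Lambda$ at $t=0$. Likewise, the initial energies in (b) and (c) do not converge to the energy of the limit.
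\end{Remark}

\section{The momentum estimate}\label{s:3}

In this section we prove Theorem~\ref{thm:est}. Constants depend on $L,T,a,\gamma$ and $\alpha$.

\subsection{Choice of a frame}
For $g\in L^2((0,T)\times\T)$ and $z\in\R^3$ put $\langle g\rangle_z(x)=\int_0^Tg(t,x+tz)\dd t$. Its $k$-th Fourier coefficient is $\int_0^T\hat g(t,k)e^{2\pi itk\cdot z}\dd t$. Plancherel's theorem in the component of $z$ along $k$ gives the averaging estimate (cf.\ \cite{GLPS})
\[
\int_{|z|<1}\|\langle g\rangle_z\|^2_{H^{1/2}}\dd z\le C\|g\|_{L^2}^2 .
\]
We fix one $z$, $|z|<1$, for which
\begin{equation}\label{frame}
\|\langle ASA^\top\rangle_z\|_{H^{1/2}}+\|\langle|S|\rangle_z\|_{H^{1/2}}\le C,
\end{equation}
and evaluate all functions at $(t,x+tz)$. Then $\langle g\rangle=\int_0^Tg\dd t$, and \eqref{cont}--\eqref{mom} hold with
\[
\bw=A\bv-z .
\]
The matrices $A$, $A^{-1}$ and $\nabla A$ are bounded, and $A$ is bounded in $C^\alpha([0,T];C^0)$. Since $\Div A^\top=0$, we may replace $P$ by $P+1$. Thus
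\begin{equation}\label{basic}
P\ge1,\qquad \eta\le CP,\qquad|\bfm|+|\bfm||\bw|\le C(\eta|\bw|^2+P).
\end{equation}
Throughout this section $g_j=e^{4^{-j}\Delta}g$ for $j\ge-2$, and
\[
\BB=\big\langle\eta\bw\otimes\bw+P\Id\big\rangle .
\]

\subsection{Convex test functions}

\begin{Lemma}\label{lem:convex}
Let $\phi\in C^\infty(\T)$ satisfy $H:=\Id+\nabla^2\phi\ge0$. Then $\int\BB:H_J\le C2^{(1-2\alpha)J}$ for all $J\ge0$, with $C$ independent of $\phi$.
\end{Lemma}

\begin{proof}
Periodicity and $\partial_i^2\phi\ge-1$ give $|\partial_i\phi|\le1$. Hence
\begin{equation}\label{Hj}
H_j\ge0,\qquad|H_j|\le\tr H_j\le C2^j,\qquad\int\tr H_j=3,\qquad\|H_j\|_{L^2}\le C2^{j/2}.
\end{equation}
Put $\xi^0=\nabla\phi_0$ and $\xi^j=\nabla(\phi_j-\phi_{j-1})=-\int_{4^{-j}}^{4^{1-j}}\nabla e^{\tau\Delta}\tr H\dd\tau$ for $j\ge1$. For these $\tau$, the gradient of the heat kernel is bounded by $C2^j$ times the heat kernel at time $4^{2-j}$. Moreover $\tr H_{-2}\ge c>0$. Therefore
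\begin{equation}\label{xi}
|\xi^j|\le C\min\{1,2^{-j}\tr H_{j-2}\},\qquad j\ge0 .
\end{equation}
Set $M_j=\int\BB:H_j$ and $M=\max_{-2\le j\le J}M_j$. Then $3T\le M_j\le C2^j$.

Extend $A$ constantly in time outside $[0,T]$, and let $A^j$ be its mollification in time at scale $2^{-j}$. We have $|A^j-A|\le C2^{-\alpha j}$, $|\partial_tA^j|\le C2^{(1-\alpha)j}$ and $|\nabla A^j|\le C$. We test \eqref{mom} with
\[
\psi=\sum_{j=0}^J(A^j)^\top\xi^j,\qquad\nabla\psi=A^\top\nabla^2\phi_J+\sum_{j=0}^J(A^j-A)^\top\nabla\xi^j+O(J+1),
\]
multiplied by time cut-offs of total variation $2$ which increase to one. The cut-offs contribute $O(J+1)$, because $\bfm$ is bounded in $L^\infty_tL^1_x$. The first term of $\nabla\psi$ contributes
\[
\iint\big(\eta(\bw+z)\otimes\bw+PAA^\top-ASA^\top\big):\nabla^2\phi_J .
\]
Testing \eqref{cont} with $z\cdot\nabla\phi_J$ shows that the part containing $z$ is $O(1)$. As $AA^\top\ge c\Id$, we obtain
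\begin{align*}
cM_J\le{}&C(J+1)+\int\langle ASA^\top\rangle:\nabla^2\phi_J+C\sum_{j=0}^J2^{(1-\alpha)j}\iint|\bfm||\xi^j|\\
&+C\sum_{j=0}^J2^{-\alpha j}\iint\Big(|\bfm||H_j\bw|+(P+|S|)|H_j|\Big).
\end{align*}
By \eqref{Hj} and \eqref{xi}, $\|\nabla\xi^j\|_{H^{-1/2}}^2\le C\|\xi^j\|_{L^2}\|\nabla\xi^j\|_{L^2}\le C$. So \eqref{frame} bounds the second term on the right by $C(J+1)$. The Cauchy--Schwarz inequality, \eqref{basic} and \eqref{xi} give
\[
\iint|\bfm||\xi^j|\le C\Big(\iint\eta|\xi^j|^2\Big)^{1/2}\le C\Big(2^{-j}\iint P\tr H_{j-2}\Big)^{1/2}\le C(2^{-j}M)^{1/2}.
\]
Since $|H_j\bw|^2\le C2^j\,\bw\cdot H_j\bw$, we have $\iint|\bfm||H_j\bw|\le C(2^jM)^{1/2}$. Finally, $\iint(P+|S|)|H_j|\le M_j+C2^{j/2}\le C(2^jM)^{1/2}$. Altogether
\[
M_J\le C2^{(1/2-\alpha)J}M^{1/2}.
\]
The same bound holds for $M_j$ with $j<J$. Hence $M\le C2^{(1-2\alpha)J}$.
\end{proof}

We now use Serre's argument \cite{Se}. For every smooth $f>0$ on $\T$ with $\int f=1$ there is $\phi\in C^\infty(\T)$ with $H=\Id+\nabla^2\phi>0$ and $\det H=f$, see \cite{Li}. The field $\BB_J$ is smooth and positive definite, so we may take $f$ proportional to $(\det\BB_J)^{1/2}$. Since $\BB_J:H\ge3(f\det\BB_J)^{1/3}$ and $\int\BB_J:H=\int\BB:H_J$, Lemma~\ref{lem:convex} gives $\int(\det\BB_J)^{1/2}\le C2^{\frac32(1-2\alpha)J}$. All eigenvalues of $\BB_J$ are at least $\langle P_J\rangle$, and the largest is at least $\frac13\tr\BB_J$. Consequently
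\begin{equation}\label{det}
\iint P_J\,(\tr\BB_J)^{1/2}\le C2^{\frac32(1-2\alpha)J},\qquad J\ge0.
\end{equation}

\subsection{Proof of Theorem \ref{thm:est}}
Let $J\ge1$ and $r=2^{-J}$. For any $g$ we have $|g_J|+r|\nabla g_J|\le C|g|_{J-1}$. Hence \eqref{mom}, \eqref{basic}, \eqref{frame} and the embedding $H^{1/2}\subset L^3$ give, at every $x$,
\begin{equation}\label{sup}
\sup_t|\bfm_J|\le\frac1T\langle|\bfm_J|\rangle+\langle|\partial_t\bfm_J|\rangle\le\frac Cr\big(\tr\BB_{J-1}+\langle|S|\rangle_{J-1}\big)\le C\max\{r^{-1}\tr\BB_{J-1},\,r^{-2}\}.
\end{equation}
By the Cauchy--Schwarz and Jensen inequalities,
\begin{equation}\label{cs}
|\bfm_J|^2\le\eta_J\,(\eta|\bv|^2)_J\le Cr^{-3}\eta_J,\qquad\eta_J^\gamma\le CP_{J-1}.
\end{equation}
Let $R>0$. We split $\iint|\bfm_J|^2$ into three parts. The set $\{\eta_J\le R\}$ contributes at most $CR$. The set where $\eta_J>R$ and the maximum in \eqref{sup} equals $r^{-2}$ contributes at most
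\[
Cr^{-2}\iint_{\{\eta_J>R\}}|\bfm_J|\le Cr^{-2}\Big(\iint_{\{\eta_J>R\}}\eta_J\Big)^{1/2}\le Cr^{-2}R^{\frac{1-\gamma}2}.
\]
On the remaining set, \eqref{sup} and \eqref{cs} give
\[
|\bfm_J|^2\le C(r^{-3}\eta_J)^{3/4}(r^{-1}\tr\BB_{J-1})^{1/2}\le Cr^{-\frac{11}4}R^{\frac34-\gamma}P_{J-1}(\tr\BB_{J-1})^{1/2}.
\]
With \eqref{det} we arrive at
\[
\iint|\bfm_J|^2\le C\Big(R+r^{-2}R^{\frac{1-\gamma}2}+r^{-\frac{11}4-\frac32(1-2\alpha)}R^{\frac34-\gamma}\Big).
\]
Take $R=r^{-2+\delta}$. As $\delta\downarrow0$ and $\alpha\uparrow\frac12$, the exponent of $r$ in the last term tends to $2\gamma-\frac{17}4$. This exceeds $-2$ exactly when $\gamma>9/8$. We can therefore fix $\delta$, $\alpha$ and $s\in(0,1)$ so that $\iint|\bfm_J|^2\le C2^{(2-3s)J}$. Since $\|\bfm\|^2_{H^{-1+s}}\le C\sum_{J\ge1}2^{(2s-2)J}\|\bfm_J\|_{L^2}^2$, the theorem follows. \qed

\section{Proof of Theorem \ref{thm:main}}\label{s:4}

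We combine the pathwise scheme of \cite{BFHM} with the observation of \cite{LZ} that \eqref{est} can replace integrability of the momentum. By \cite[Theorem~2.5]{BFHM} we may assume $\gamma\le3/2$. We also exclude the trivial case $\vr_0=0$.

\subsection{Stochastic compactness}
Put $\vr_{0,n}=\min\{\vr_0,n\}$, $\bq_{0,n}=(\vr_{0,n}/\vr_0)^{1/2}\bq_0$ and $p_n(z)=p(z)+n^{-4}(z^2+z^4)$. The energy density associated with $p_n$ contains the additional term $n^{-4}(\eta^2+\eta^4/3)$. The data converge in $\mathcal X$, and their energies converge to $\E_0$.

We apply \cite[Theorem~5.1]{BFHM}, which does not need $\gamma>3/2$. It provides a stochastic basis, a Wiener process $W_n$ with flow $\varphi_n$, and an adapted pair $(\eta_n,\bv_n)$ which is almost surely a dissipative weak solution with these data and with $P_n=p_n(\eta_n)$. The pressure estimate in the proof of that theorem gives $\eta_n\in L^5((0,T)\times\T)$ almost surely.

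The energy inequality bounds $\E_n$ in $L^\infty(0,T)$ and $\Ds_n$ in $L^1(0,T)$ by deterministic constants. The mass is bounded below and $\eta_n$ is bounded in $L^\gamma$, so $\eta_n(t)\ge c$ on a set of measure at least $c>0$. This controls the mean of $\bv_n$. Hence the norms of $\bv_n$ in $L^2_tH^1_x$ and of $(\eta_n,\bfm_n)$ in $C^{1/2}_tH^{-3}_x$ are bounded in terms of $\|\nabla\varphi_n\|_{L^\infty}$, whose law does not depend on $n$. The laws of $(\eta_n,\bfm_n,\bv_n,\varphi_n,W_n)$ are thus tight. By the Jakubowski--Skorokhod theorem \cite{Ja}, we may pass to a subsequence and change the probability space so that, almost surely,
\begin{equation}\label{conv}
\begin{gathered}
(\eta_n,\bfm_n)\to(\eta,\bfm)\ \text{ in }C_{\rm weak}([0,T];\mathcal X),\qquad\bv_n\rightharpoonup\bv\ \text{ in }L^2(0,T;H^1),\\
\varphi_n\to\varphi\ \text{ in }C^\alpha([0,T];C^2),\qquad W_n\to W\ \text{ in }C([0,T]).
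\end{gathered}
\end{equation}
Here $\alpha$ is the exponent from Theorem~\ref{thm:est}. The almost sure properties of the approximations are preserved, and $\varphi$ is the flow of $W$. Independence of the increments of $W_n$ from the past passes to the limit. So $W$ is a Wiener process for the augmented filtration of $(\eta,\bfm,\bv,W)$, see \cite[Chapter~2]{BFH}.

It remains to show that $\bfm=\eta\bv$ and that $(\eta,\bv)$ is a dissipative weak solution. We fix a sample at which \eqref{conv} holds. Constants and subsequences may depend on it, which is harmless because the limit is already fixed. A bar denotes a weak limit. Note that $\bw_n\rightharpoonup\bw$ in $L^2_tH^1_x$.

\subsection{The convective term}\label{s:conv}
Theorem~\ref{thm:est} bounds $\bfm_n$ in $L^2_tH_x^{-1+s}$, and $\bfm_n\to\bfm$ in $C_tH_x^{-2}$. By interpolation,
\begin{equation}\label{mstrong}
\bfm_n\to\bfm\quad\text{in }L^2(0,T;H^{-1+s/2}).
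\end{equation}
Let $T_k(z)=kT_1(z/k)$, where $T_1$ is smooth and concave, $T_1(z)=z$ for $z\le1$, and $T_1(z)=2$ for $z\ge3$. By \eqref{ren},
\begin{equation}\label{Tk}
T_k(\eta_n)\to\ov{T_k}\quad\text{in }C([0,T];H^{-1}),
\end{equation}
so that $T_k(\eta_n)\bv_n\rightharpoonup\ov{T_k}\,\bv$. The energy bound gives $\iint(\eta_n-T_k(\eta_n))(1+|\bv_n|)\le Ck^{(1-\gamma)/2}$. Thus $\ov{T_k}\to\eta$ and $\ov{T_k}\,\bv\to\bfm$ in $L^1$, whence $\bfm=\eta\bv$. By convexity of $|\bfm|^2/\eta$ we have $\eta|\bv|^2\in L^\infty_tL^1_x$.

If $\bfm\in L^1\cap H^{-1}$, $\bff\in H^1$ and $|\bfm||\bff|\in L^1$, then $\int\bfm\cdot\bff$ equals the duality pairing $\langle\bfm,\bff\rangle$. This follows by truncating and mollifying $\bff$. Hence \eqref{mstrong} yields
\begin{equation}\label{kin}
\bfm_n\otimes\bw_n\to\bfm\otimes\bw\ \text{ in }\mathcal D',\qquad\int\eta_n|\bv_n|^2\rightharpoonup\int\eta|\bv|^2\ \text{ in }L^1(0,T).
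\end{equation}

\subsection{Pressure estimates}
Put $q=6/s$ and $q_*=2q/(q+2)$, so that $W^{1,q_*}\subset H^{1-s/2}$. Let $\K=\nabla\Delta^{-1}$, with $\K1=0$. The commutator theorem of Coifman and Meyer \cite{CM} gives
\begin{equation}\label{CM}
\big\|[w_j,\partial_j\K]b\big\|_{W^{1,q_*}}\le C\|\bw\|_{H^1}\|b\|_{L^q},
\end{equation}
with summation over $j$. Consider a solution of \eqref{mom} in the above classes with $P\in L_{t,x}^{1+1/q}$. Suppose that $\partial_tb+\Div(b\bw)=g$, where $b\in L^\infty_tL^q_x\cap L^{q+1}_{t,x}$ and $g\in L^2_tL^{q_*}_x$. Then, for $\zeta\in C_c^\infty(0,T)$,
\begin{equation}\label{test}
\iint\zeta\,(P\Id-S):\big((\nabla\K b)A\big)=-\iint\zeta'\bfm\cdot\K b-\int_0^T\zeta\,\big\langle\bfm,\K g+[w_j,\partial_j\K]b\big\rangle\dd t .
\end{equation}
Indeed, a spatial mollification $b_\ep$ solves the same equation with a source that converges to $g$ in $L^2_tL_x^{q_*}$, by \cite{DL}. One tests \eqref{mom} with $\zeta\K b_\ep$ and lets $\ep\to0$ by means of \eqref{CM}.

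We now freeze the coefficients, as in \cite{BFHM}. Composing the unknowns with $\varphi(t_i)^{-1}$ replaces $\varphi_n(t)$ by $\varphi_n(t)\circ\varphi(t_i)^{-1}$. This preserves the equations and all spatial integrals, and it changes our norms by factors bounded independently of $t_i$. Given $\varkappa\in(0,1)$, we can thus divide $(0,T)$ into finitely many intervals $I=(t_i,t_{i+1})$ such that, in these coordinates,
\begin{equation}\label{freeze}
|A_n-\Id|+|A-\Id|\le\varkappa\quad\text{on }I\times\T\text{ for all large }n .
\end{equation}

Take $b_n=(1+P_n)^{1/q}$. It is bounded in $L^\infty_tL^q_x$, and it lies in $L_{t,x}^{q+1}$ because $\eta_n\in L^5_{t,x}$. By truncation, \eqref{ren} extends to $b_n$, with a source $|g_n|\le Cb_n|\Div\bw_n|$. Let $\zeta$ increase to $\one_I$ in \eqref{test}. The right-hand side, the viscous term and the contribution of the mean of $b_n$ are bounded uniformly in $n$. Since $\nabla\K$ is bounded on $L^{q+1}$, we get
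\[
\int_I\int P_nb_n\le C+C\varkappa\int_I\int(1+P_n)^{1+1/q}.
\]
For small $\varkappa$ the last term can be absorbed. Hence
\begin{equation}\label{pres}
\limsup_{n\to\infty}\iint P_n^{1+1/q}<\infty .
\end{equation}
It follows that $P_n-p(\eta_n)\to0$ in $L^1$ and that $P_n\rightharpoonup\ov p$ in $L^{1+1/q}$ along a subsequence. The limit satisfies \eqref{cont} and \eqref{mom} with $P=\ov p$ and $S=\mathbb S(\nabla\bv A)$.

\subsection{Strong convergence of the density}
Apply \eqref{test} to the approximations with $b_n=T_k(\eta_n)$, and to the limit with $b=\ov{T_k}$. By \eqref{Tk} and \eqref{CM},
\[
\K g_n+[w_{n,j},\partial_j\K]b_n\rightharpoonup\K\ov g+[w_j,\partial_j\K]b\quad\text{in }L^2(0,T;H^{1-s/2}).
\]
In view of \eqref{mstrong} the right-hand sides of \eqref{test} converge, and so do the left-hand sides. Put $\nu=2\mu+\lambda$. We have $\int\mathbb S(\nabla\bv):\nabla\K b=\nu\int b\Div\bv$ and $\Div\bw=\tr(\nabla\bv A)$. Thus \eqref{freeze} gives
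\[
\Big|\int(P_n\Id-S_n):\big((\nabla\K b_n)A_n\big)-\int(P_n-\nu\Div\bw_n)b_n+\int P_n\int b_n\Big|\le C_k\varkappa h_n(t),
\]
where $h_n=\|P_n\|_{L^{1+1/q}}+\|\nabla\bv_n\|_{L^2}$, computed in the original coordinates. Along a subsequence $h_n\rightharpoonup h$ in $L^1(0,T)$, and the same estimate holds for the limit with $h$ in place of $h_n$. Moreover $\int b_n\to\int b$ uniformly in time. Therefore the two sides of
\begin{equation}\label{flux}
\int\big(\ov{pT_k}-\ov p\;\ov{T_k}\big)=\nu\int\big(\ov{T_k\Div\bw}-\ov{T_k}\Div\bw\big)
\end{equation}
differ by at most $C_k\varkappa h(t)$ for a.a.\ $t$. As $\varkappa$ is arbitrary, the effective viscous flux identity \eqref{flux} holds.

The rest is the argument of \cite{FNP}. We have $\ov p\ge p(\eta)$, $\ov{T_k}\le T_k(\eta)$ and $(p(y)-p(z))(T_k(y)-T_k(z))\ge a|T_k(y)-T_k(z)|^{\gamma+1}$. So the left-hand side of \eqref{flux} is non-negative, and
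\[
\limsup_n\|T_k(\eta_n)-T_k(\eta)\|_{L^{\gamma+1}_{t,x}}^{\gamma+1}\le C\limsup_n\|T_k(\eta_n)-T_k(\eta)\|_{L^2_{t,x}},
\]
with $C$ independent of $k$. Since $\gamma+1>2$,
\begin{equation}\label{osc}
\sup_k\limsup_n\|T_k(\eta_n)-T_k(\eta)\|_{L_{t,x}^{\gamma+1}}<\infty .
\end{equation}
By \cite[Lemma~3.8]{FN}, a weak $L^1$ limit of renormalised solutions, whose velocities converge weakly in $L^2_tH^1_x$, is renormalised as soon as \eqref{osc} holds with an exponent larger than $2$. We apply this after extending $(\eta_n,\bw_n)$ by $(\vr_{0,n},0)$ to negative times. Thus $\eta$ satisfies \eqref{ren}.

Let $L_k(z)=z\int_1^zT_k(y)y^{-2}\dd y$, which is admissible in \eqref{ren} up to a linear function. Comparing the equations for $L_k(\eta_n)$ and $L_k(\eta)$, and using \eqref{flux}, we find for a.a.\ $t$
\[
\int\big(\ov{L_k}-L_k(\eta)\big)(t)=\int_0^t\!\!\int\big(T_k(\eta)\Div\bw-\ov{T_k\Div\bw}\big)\le\int_0^t\!\!\int\big(T_k(\eta)-\ov{T_k}\big)\Div\bw .
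\]
As $k\to\infty$, $T_k(\eta)-\ov{T_k}$ tends to zero in $L^1$, and hence in $L^2$ by \eqref{osc}. We conclude that $\ov{\eta\log\eta}=\eta\log\eta$. By strict convexity $\eta_n\to\eta$ in $L^1$, and so $\ov p=p(\eta)$. By \eqref{kin} and \eqref{pres}, $\E_n\rightharpoonup\E$ in $L^1(0,T)$. The dissipation is weakly lower semicontinuous, so \eqref{energy} passes to the limit. This proves Theorem~\ref{thm:main}. \qed

\section{The building block}\label{s:5}

From now on $1<\gamma<9/8$. Let $I$ be a bounded open interval, $\mathcal O\subset\R^3$ an open parallelepiped, and $N$ a large multiple of $16$. We call \emph{roots} those cubes of the grid of mesh $1/(2N)$ whose closure lies in $\mathcal O$. The next proposition turns a fixed part of the constant stress $\Id$ into kinetic energy of droplets with density $\sigma$ and velocity $\bV$. The function $g$ will control their viscous stress.

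\begin{Proposition}\label{prop:block}
There is $c_*>0$, depending only on $\gamma$, such that for all $I$ and $\mathcal O$ and all large $N$ there exist smooth functions $\sigma(t,y),\sigma_0(y)\ge0$, a smooth symmetric matrix field $\Sigma$, a vector field $\bV$ which is smooth near $\supp\sigma$, and a function $g\ge0$, with the following properties. All limits refer to $N\to\infty$, and $C$ does not depend on $N$.
\begin{enumerate}[{\rm(a)}]
\item $\sigma$, $\sigma_0$ and $\Sigma$ vanish outside the roots, $\sigma-\sigma_0$, $\sigma\bV$ and $\Sigma$ vanish near $\partial I$, and
\begin{equation}\label{lin}
\partial_t\sigma+\Div(\sigma\bV)=0,\qquad\partial_t(\sigma\bV)+\Div(\sigma\bV\otimes\bV+\Sigma)=0 .
\end{equation}
\item $\|\sigma_0\|_{L^\infty}+\sup_t(\|\sigma\|_{L^\gamma}+\|g\|_{L^2})\to0$, and on $\supp\sigma$ we have
\[
|\nabla\bV|+|\bV|\Big(1+|\nabla\sigma_0|+\frac{|\nabla\sigma|}{1+\sigma}\Big)\le Cg .
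\]
\item $\Sigma\ge\big(N(\sigma^\gamma+g)-1\big)\Id$.
\item The mean value of $\sigma\bV\otimes\bV+\Sigma$ over a root tends to zero, uniformly in $t$ and in the root.
\item $\iint\sigma\bV\otimes\bV\ge c_*|I||\mathcal O|\,\Id$.
\end{enumerate}
\end{Proposition}

\subsection{Two stress fields}
Let $Y(y)=y\otimes y/|y|^4$ and $Y^D=Y\one_{B_D}$. Fix $\zeta_0\in C_c^\infty(B_1;[0,1])$ equal to one near the origin. For $\psi=\frac12\zeta_0\log|y|$, the integrable field $Z=\Delta\psi\,\Id-\nabla^2\psi$ equals $Y$ near the origin and is smooth elsewhere. So $Z^D=D^{-2}Z(\cdot/D)$ is supported in $B_D$, and
\begin{equation}\label{star}
\Div Z^D=0,\qquad\int Z^D=0,\qquad Z^D\ge Y^D-CD^{-2}\one_{B_D}\Id .
\end{equation}

The second field is built from struts. The \emph{strut} from $x$ to $x'$ with thrust $F\ge0$ is $F\,e\otimes e$ times the length measure on $[x,x']$, where $e=(x'-x)/|x'-x|$. Its divergence is $Fe(\delta_x-\delta_{x'})$. Let $\ba$ run through the eight corners $\{\pm1\}^3$, and put $\ba_s=(a_1s_1,a_2s_2,a_3s_3)$ for $s\in(0,1)^3$. Join each $\ba_s$ to $\ba$ with thrust $|\ba-\ba_s|$. On each edge of direction $e_i$ of the box with corners $\ba_s$, place a strut with thrust $1-s_i$. The forces at the points $\ba_s$ cancel. Let $\Theta$ be twice the average over $s$ of the sum of these struts. Then $\Div\Theta=-\sum_\ba\ba\,\delta_\ba$, and $\Theta$ is supported in $[-1,1]^3$.

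On this cube the edges contribute $\operatorname{diag}((1-|y_i|)^2)$ to $\Theta$. The struts ending at $\ba$ contribute at most $2\int_{|x|_\infty}^\infty t^{-5}\dd t\;x\otimes x\le CY(x)$ at the point $\ba-x$. Hence, for $D\le\ell\le2D$, the field $\Theta^\ell=\ell^{-2}\Theta(\cdot/\ell)$ satisfies $\Div\Theta^\ell=-\sum_\ba\ba\,\delta_{\ell\ba}$ and
\begin{equation}\label{theta}
\frac{\one_{\{|y|_\infty\le D/2\}}}{16D^2}\,\Id\le\Theta^\ell(y)\le C\sum_\ba Y^D(y-\ell\ba)+\frac{C\one_{\{|y|_\infty\le2D\}}}{D^2}\,\Id .
\end{equation}

\subsection{A single cage}
Let $\chi=c\exp(-1/(1-|y|^2))\one_{B_1}$ be the standard mollifier, and put $\chi_r=r^{-3}\chi(\cdot/r)$. Write $y\chi=-\nabla\omega$ with $\omega$ smooth and supported in $\ov B_1$. Let $D,M>0$, and let $\ell(t)\in[D,2D]$, $r(t)\in(0,D/4]$ and $F(t)\ge0$ be smooth. The corresponding \emph{cage} centred at the origin consists of the eight \emph{droplets} $\ov B_r(\ell\ba)$ and the fields
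\begin{gather*}
\sigma=M\sum_\ba\chi_r(y-\ell\ba),\qquad\bV=\dot\ell\ba+\frac{\dot r}r(y-\ell\ba)\quad\text{near }\ov B_r(\ell\ba),\\
\Sigma=M\ddot\ell\;\Theta^\ell*\chi_r+\sum_\ba\Big[\frac{M\ddot r}{r^2}\,\omega\Big(\frac{y-\ell\ba}r\Big)\Id+F\,(Z^D*\chi_r)(y-\ell\ba)\Big].
\end{gather*}
The particles of a droplet have acceleration $\ddot\ell\ba+\ddot r(y-\ell\ba)/r$, so \eqref{lin} holds. The fields $\sigma$ and $\Sigma$ are supported in the \emph{cell} $\{|y|_\infty<4D\}$. The droplets do not meet the \emph{core} $\{|y|_\infty\le D/4\}$. From \eqref{lin} and $\sum_\ba\ba\otimes\ba=8\Id$ we get
\begin{equation}\label{virial}
\int(\sigma\bV\otimes\bV+\Sigma)=\frac12\frac{\mathrm d^2}{\mathrm dt^2}\int\sigma\,y\otimes y=4M(\ell^2+c_\chi r^2)''\,\Id,\qquad\int\sigma\bV\otimes\bV\ge8M\dot\ell^2\,\Id ,
\end{equation}
where $c_\chi=\int y_1^2\chi$.

\begin{Lemma}\label{lem:cage}
There is an absolute constant $C_0\ge1$ such that, if $M\ddot\ell\ge F_+-F_-$ with $F_\pm\ge0$ and $F\ge C_0(F_-+M|\ddot r|)$, then
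\[
\Sigma\ge\Big(\frac{F_+}{16D^2}\one_{\rm core}+\frac F{C_0r^2}\one_{\rm droplets}-\frac{C_0F}{D^2}\one_{\rm cell}\Big)\Id .
\]
\end{Lemma}

\begin{proof}
Use the lower bound in \eqref{theta} for $F_+\Theta^\ell$, the upper bound for $F_-\Theta^\ell$, and \eqref{star}. If $C_0$ is large, at least $\frac F2\sum_\ba(Y^D*\chi_r)(y-\ell\ba)$ is left over. The field $Y*\chi$ is continuous and positive definite, so $Y^D*\chi_r\ge cr^{-2}\Id$ on $\ov B_r$. This absorbs the term containing $\omega$ and gives the claim.
\end{proof}

\subsection{A hierarchy of cages}
Fix an integer $J\ge120/(9-8\gamma)$ and put
\[
\kappa=\frac1{8C_0^2J},\qquad\ep=N^{-40},\qquad n=\Big(\frac N{16}\Big)^3,\qquad D_j=N^{-j-1},\qquad\Pi_j=\Big(\frac{\kappa n}{32}\Big)^j .
\]
In the rest of this section, $C$ may depend on $\gamma,J,I,\mathcal O$, but not on $N$.

\emph{Space.} The nodes of generation $0$ are the roots. Each root is its own core, of half-side $D_0/4$. For $1\le j\le J$, the core of a node of generation $j-1$ is divided into $n$ cubes of half-side $4D_j$. These are the cells of its children. Every node $Q$ of generation $j\ge1$ carries a cage with $D=D_j$, centred in its cell. We write $Q_0,\dots,Q_{j-1}$ for its ancestors. The fields $\sigma$ and $\Sigma$ are the sums over all cages. A droplet stays in the cell of its node and outside the core, so all droplets are disjoint.

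\emph{Time.} Fix even functions $\beta,\theta\in C_c^\infty((-1,1);[0,1])$ with $\theta=1$ on $[-\frac12,\frac12]$ and $\beta=1$ on $\supp\theta$. Each node has time intervals called \emph{slots} and \emph{windows}, defined as follows.
\begin{itemize}
\item A root has the single slot $I$. The middle half of $I$ is divided into $1/\ep$ equal windows.
\item Each window of a node is divided into $2n$ equal intervals. The $k$-th and the $(2n+1-k)$-th of them are slots of its $k$-th child.
\item The windows of a node other than a root are the middle halves of its slots.
\end{itemize}
Windows of generation $j$ have length $\tau_j=\frac12|I|\ep(4n)^{-j}$. Nodes with the same root and the same generation have disjoint slots. Let $\beta_Q$ and $\theta_Q$ be the sums of the copies of $\beta$ and $\theta$ rescaled to the slots of $Q$.

Now let $Q$ be a node of generation $j\ge1$, and abbreviate $D=D_j$, $\Pi=\Pi_{j-1}$, $\tau=\tau_{j-1}$.

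\emph{Masses.} Put $M^*=2\kappa\Pi D\tau^2$, so that $M^*/D^3$ is comparable to $\ep^2N^{5-j}$. We choose
\[
M=\ep^{4/3}D^3\quad\text{if }j<J,\qquad M=M^*\quad\text{if }j=J .
\]
For large $N$ we have $M^*\le M\le\ep^{4/3}D^3$ in both cases.

\emph{Motion.} Outside the windows of the parent, let $\ell^2=2D^2$. On each of these windows solve
\begin{equation}\label{ode}
\tfrac12M(\ell^2)''=\kappa\Pi D^3\Big(n\beta_Q-\sum_{Q'}\beta_{Q'}\Big),
\end{equation}
starting from rest. Here $Q'$ runs through all $n$ children of $Q_{j-1}$. The bracket has mean zero and is even about the midpoint of the window. So $\ell^2$ returns to rest at $2D^2$, and $\ell$ is smooth. Let $G$ be the primitive of the bracket which vanishes at the ends of the window. Then $|G|\le\tau$ and $M\ell\dot\ell=\kappa\Pi D^3G$. Since $M\ge M^*$, it follows that
\begin{equation}\label{ell}
D^2\le\ell^2\le3D^2,\qquad|\dot\ell|\le\frac{\kappa\Pi D^2\tau}M,\qquad M\dot\ell^2\le\tfrac12\kappa\Pi D^3 .
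\end{equation}
Hence \eqref{ode} gives $M\ddot\ell\ge F_+-F_-$, where
\[
F_+=\tfrac12\kappa n\Pi D^2\beta_Q=16D^2\Pi_j\beta_Q,\qquad F_-=2\kappa\Pi D^2\beta_{Q_{j-1}} .
\]

\emph{Radii and forces.} Let $e=1$ if $j<J$, and $e=3+80/J\le4$ if $j=J$. Put $h_{-1}=\ep^{1/3}$ and $h_i=\ep N^{-ei}$ for $i\ge0$. Define $r=hD$ and $F$ by
\[
\log h=\log h_{-1}+\sum_{i=0}^{j-1}\theta_{Q_i}\log\frac{h_i}{h_{i-1}},\qquad F=4C_0\kappa D^2\sum_{i=0}^{j-1}\Pi_i\beta_{Q_i}.
\]
Thus a droplet is compressed further whenever one more of its ancestors provides a large stress.

Finally, $\sigma_0$ is the value of $\sigma$ near $\partial I$. On a droplet we set $g=Nv/r$, where $v=|\dot r|+|\dot\ell|$. Elsewhere $g=0$.

\subsection{Proof of Proposition \ref{prop:block}}
We say that $Q$ is \emph{at stage $i$} at time $t$ if $i$ is the largest index below $j$ with $t\in\supp\theta_{Q_i}$. In that case $h_i\le h\le h_{i-1}$ and $F\ge4\kappa D^2\Pi_i$. If there is no such index, the cage is at rest in its initial state. Its density is then at most $C\ep^{4/3}h_{-1}^{-3}=C\ep^{1/3}$.

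\begin{Lemma}\label{lem:par}
At stage $i$ we have
\[
\frac{M^\gamma r^{2-3\gamma}}{D^2}+\frac{M(|\ddot r|+\dot r^2/r)}{D^2}+\frac{rv^2}{D^3}+\frac{rv}{D^2}\le CN^{-3}\,\Pi_i .
\]
\end{Lemma}

\begin{proof}
Put $\bar M=M/D^3$. As $\Pi_i$ is comparable to $N^{3i}$, we multiply each term by $N^{-3i}$ and show that the result is at most $CN^{-3}$.

The first term gives at most $\bar M^\gamma h_i^{2-3\gamma}N^{-3i}$. For $j<J$ this is bounded by $\ep^{2-5\gamma/3}\le\ep^{1/8}=N^{-5}$. For $j=J$ it is monotone in $i$, so it suffices to evaluate it at $i=0$ and $i=J$. At $i=0$ it is at most $CN^6\ep^{2-\gamma}$. Since $h_J=\ep^3N^{-3J}$, at $i=J$ it is at most
\[
CN^6\ep^{6-7\gamma}N^{-(9-8\gamma)J}\le CN^6\ep^{-2}\ep^3 .
\]
This is the step that determines the threshold $9/8$.

Next, $|\dot r|\le\nu r$ and $|\ddot r|\le\nu^2r$, where $\nu=CN$ if $i=0$ and $\nu=C\ep^{-1}N^{3i+1}$ if $i\ge1$. For $i=0$ we have $h\le\ep^{1/3}$. For $i\ge1$ we have $h\le\ep N^{1-i}$ and $D\le N^{-i-2}$. In both cases
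\[
\bar MhD^2\nu^2N^{-3i}\le C\ep^{1/3},\qquad h^3\nu^2N^{-3i}\le CN^5\ep .
\]
This bounds the second term and the part $r\dot r^2/D^3$ of the third.

If $\dot\ell\ne0$, then $i=j-1$ and $h=h_{j-1}$. By \eqref{ell}, $|\dot\ell|\le C\ep/(\bar MD)$, and so
\[
r\dot\ell^2D^{-3}N^{-3i}\le Ch_{j-1}\ep^2\bar M^{-2}N^{j+7}.
\]
For $j<J$ this equals $CN^8\ep^{1/3}$. For $j=J$ it is at most $CN\ep$, because $h_{J-1}\le\ep^3N^{4-3J}$. Finally, the fourth term is at most $h$ plus the third.
\end{proof}

At a given time, at most $n^{j-i}$ nodes of generation $j$ under a given root are at stage $i$. Moreover $\Pi_in^{j-i}D_j^3\le D_0^3$. Summing over the nodes under one root which are at some stage $i=i(Q)$, we find
\begin{equation}\label{count}
\sum_Q\Pi_{i(Q)}D^3\le J^2D_0^3 .
\end{equation}

Property (a) holds by construction.

(b) A droplet contributes at most $CM^\gamma r^{3-3\gamma}$ to $\int\sigma^\gamma$ and at most $CN^2rv^2$ to $\int g^2$. By Lemma~\ref{lem:par} and \eqref{count}, the sums are $O(N^{-3})$ and $O(N^{-1})$. Cages at rest are covered by $\sigma_0\le C\ep^{1/3}$. On a droplet, $|\bV|+r|\nabla\bV|\le Cv$, and $|\nabla\sigma_0|\le C/r$ because $h\le h_{-1}$. For every $\delta\in(0,1)$ we have $|\nabla\chi|\le C_\delta\chi^{1-\delta}$, whence $|\nabla\sigma|/(1+\sigma)\le C_\delta(M/r^3)^\delta/r$. Since $M/r^3$ is bounded by a fixed power of $N$, this is at most $CN/r$ for small $\delta$.

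(c) We have $F\ge2C_0F_-$, and $M|\ddot r|\le CN^{-3}F$ by Lemma~\ref{lem:par}. So Lemma~\ref{lem:cage} applies to every cage. Let $\mathcal P=\sum_Q\Pi_j\beta_Q\one_{{\rm core}(Q)}$, where the sum includes the roots and $j$ is the generation of $Q$. The core terms in Lemma~\ref{lem:cage} add up to at least $\mathcal P-1$ almost everywhere. A point lies in at most $J$ cells, and each cell lies in the cores of all its ancestors. Hence the negative terms add up to at most $4C_0^2\kappa J\mathcal P=\mathcal P/2$. Thus $\Sigma\ge-\frac12\Id$ everywhere, and $\Sigma\ge(F/(C_0r^2)-\frac12)\Id$ on a droplet. If the droplet is at some stage, then $\sigma^\gamma+g\le CN^{-2}F/r^2$ by Lemma~\ref{lem:par}. Otherwise $g=0$ and $N\sigma^\gamma\le\frac12$.

(d) We sum the identity in \eqref{virial} over the cages under a root. By \eqref{ode}, the terms $M(\ell^2)''$ cancel among the children of each node. By Lemma~\ref{lem:par} and \eqref{count}, the terms $M(r^2)''$ add up to $O(N^{-3}D_0^3)$.

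(e) Consider a node $Q$ of generation $J$ and a window $(0,\tau)$ of its parent. Let $\bar\beta\in[\frac12,1]$ be the mean of $\beta$. In the first half of the window, up to an error $\tau/(2n)$, we have $G(t)=-\bar\beta t$ before the slot of $Q$ and $G(t)=\bar\beta(\tau/2-t)$ after it. So $|G|\ge\tau/20$ on $(\tau/8,3\tau/8)$ outside this slot. As $M=M^*$, we have $M\dot\ell^2\ge\kappa\Pi D^3G^2/(6\tau^2)$. By \eqref{virial}, the $n$ children together contribute at least $c\kappa\Pi_{J-1}D_{J-1}^3\tau\,\Id$ during the window, with $c$ absolute. Under one root, the windows of generation $J-1$ have total length $2^{-J}|I|$. Furthermore, $\Pi_{J-1}D_{J-1}^3/D_0^3$ is a positive number depending only on $J$. For large $N$ the roots fill at least half of $\mathcal O$, and (e) follows. \qed

\section{Proof of Theorem \ref{thm:flex}}\label{s:6}

Since $A=\Id$, we write $(\vr,\bu)$ in place of $(\eta,\bv)$.

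\subsection{Subsolutions}
A \emph{subsolution} is a smooth triple $(\vr,\bu,\RR)$ on $[0,T]\times\T$, with $\vr>0$ and $\RR$ symmetric and positive definite, such that
\begin{equation}\label{sub}
\partial_t\vr+\Div(\vr\bu)=0,\qquad\partial_t(\vr\bu)+\Div\big(\vr\bu\otimes\bu+p(\vr)\Id+\RR\big)=\Div\mathbb S(\nabla\bu).
\end{equation}
Its total energy is $\mathscr H(t)=\E(t)+\int_0^t\Ds+\frac12\int\tr\RR(t)$.

Every smooth vector field with mean zero on $\T$ is the divergence of a symmetric field with mean zero, namely of $\mathbb S(\nabla\mathbf h)$ for the solution $\mathbf h$ of the Lam\'e system. We need the following one-sided refinement.

\begin{Lemma}\label{lem:force}
Let $\bff_N$ be smooth vector fields on $[0,T]\times\T$ with $\int\bff_N=0$. Suppose that
\begin{equation}\label{force}
\sup_t\Big|\int\bff_N\cdot\psi\Big|\to0\quad\text{for all }\psi\in C(\T;\R^3),\qquad\limsup_{N\to\infty}\,\sup_{t,x}\int_{B_D(x)}|\bff_N|\le CD^3\quad\text{for all }D>0.
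\end{equation}
Then for every $\delta>0$ and all large $N$ there is a smooth symmetric field $\mathbb G$ with $\Div\mathbb G=\bff_N$, $\int\mathbb G=0$ and $\mathbb G\ge-\delta\Id$.
\end{Lemma}

\begin{proof}
The field $\frac3{4\pi}\frac{y_i}{|y|}Y(y)$ has divergence $e_i\delta_0$. Let $\mathcal N_i$ be its product with $\zeta_0(y/D)$, where $D<1/4$. Put
\[
\mathbb G'=\sum_i\mathcal N_i*f_{N,i}+Z^D*\sqrt{1+|\bff_N|^2}.
\]
By \eqref{star} and \eqref{force}, $\int\mathbb G'=0$ and $\mathbb G'\ge-CD\,\Id$ for large $N$. Fix $D$ with $CD\le\delta/2$. The field $\Div\mathbb G'-\bff_N$ is the convolution of $\bff_N$ with a fixed smooth kernel. So it tends to zero uniformly, together with its spatial derivatives. We remove it by means of the Lam\'e system.
\end{proof}

\subsection{The perturbation step}

\begin{Proposition}\label{prop:pert}
For every subsolution $(\vr,\bu,\RR)$ there is a sequence of subsolutions $(\vr_N,\bu_N,\RR_N)$ such that $(\vr_N,\bu_N)=(\vr,\bu)$ near $t=0$ and $t=T$, $(\vr_N,\bu_N)\to(\vr,\bu)$ in $C([0,T];L^\gamma\times H^1)$, $\mathscr H_N\to\mathscr H$ uniformly, and
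\[
\liminf_{N\to\infty}\iint\vr_N|\bu_N|^2\ge\iint\vr|\bu|^2+\frac{c_*}{16}\iint\tr\RR .
\]
\end{Proposition}

\begin{proof}
\emph{Step 1: charts.} Divide $[0,T]$ into short intervals and $\T$ into small cubes. Consider an interval $I$ with left endpoint $t_0$ and a cube $\mathcal C$ with centre $x_0$. Let $\FF_0$ be the positive multiple of $\RR(t_0,x_0)^{1/2}$ for which $\FF_0\FF_0^\top/\det\FF_0=\frac13\RR(t_0,x_0)$. On $I\times\mathcal O$, where $\mathcal O=\FF_0^{-1}(\mathcal C-x_0)$, define
\[
\dot\Psi=\bu(t,\Psi),\qquad\Psi(t_0,y)=x_0+\FF_0y,\qquad\FF=\nabla_y\Psi .
\]
For a field $f(t,y)$ let $f^\sharp=(f/\det\FF)\circ\Psi^{-1}$. The images of these charts partition $[0,T]\times\T$ up to a null set. We fix the subdivision so fine that, in each chart,
\begin{equation}\label{chart}
\tfrac14\RR\le(\FF\FF^\top)^\sharp\le\tfrac12\RR,\qquad\tfrac12\FF_0^\top\FF_0\le\FF^\top\FF\le2\FF_0^\top\FF_0 .
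\end{equation}
Constants may now depend on the subsolution and on the charts.

\emph{Step 2: the new fields.} In each chart take the fields of Proposition~\ref{prop:block} and set
\begin{gather*}
\vr'=\vr+(\sigma-\sigma_0)^\sharp,\qquad\bU=(\FF\bV)\circ\Psi^{-1},\qquad\bu'=\bu+\frac{\sigma^\sharp}{\vr'}\bU,\qquad\mathbb M=\frac{\sigma^\sharp(\vr-\sigma_0^\sharp)}{\vr'}\,\bU\otimes\bU,\\
\RR'=\RR+(\FF\Sigma\FF^\top)^\sharp+\mathbb M+\big(p(\vr)-p(\vr')\big)\Id+\mathbb S(\nabla\bu'-\nabla\bu).
\end{gather*}
For large $N$ we have $\vr-\sigma_0^\sharp\ge\vr/2$, so $\vr'>0$ and $\mathbb M\ge0$. By (a), the new fields are smooth on $[0,T]\times\T$. The density $\vr'$ is a mixture of $\vr-\sigma_0^\sharp$, which moves with velocity $\bu$, and $\sigma^\sharp$, which moves with velocity $\bu+\bU$. Hence $(\vr',\bu')$ solves the continuity equation, and
\begin{equation}\label{mix}
\vr'\bu'\otimes\bu'+\mathbb M=(\vr-\sigma_0^\sharp)\,\bu\otimes\bu+\sigma^\sharp(\bu+\bU)\otimes(\bu+\bU).
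\end{equation}
For a smooth vector field $\psi$ on $\T$, differentiate $\int[(\sigma-\sigma_0)\dot\Psi+\sigma\FF\bV]\cdot\psi(\Psi)\dd y$ in time and use \eqref{lin}. Together with \eqref{mix}, this shows that $(\vr',\bu',\RR')$ solves the momentum equation in \eqref{sub} with the additional right-hand side
\[
\bff=\Big[(\sigma-\sigma_0)\ddot\Psi+2\sigma\dot\FF\bV+\sum_{i,j}(\sigma V_iV_j+\Sigma_{ij})\,\partial_i\partial_j\Psi\Big]^\sharp .
\]

\emph{Step 3: estimates.} By (b), $|\bu'-\bu|+|\nabla(\bu'-\bu)|\le Cg^\sharp$ and $|\mathbb M|\le C(g^2)^\sharp$. Therefore $(\vr',\bu')\to(\vr,\bu)$ in $C([0,T];L^\gamma\times H^1)$, and $\mathbb M\to0$ in $C_tL^1_x$. For every $\delta>0$ we have $p(\vr')-p(\vr)\le\delta+C_\delta(\sigma^\gamma)^\sharp$. On the other hand, (c) and \eqref{chart} give $\RR+(\FF\Sigma\FF^\top)^\sharp\ge\frac12\RR+cN(\sigma^\gamma+g)^\sharp\Id$. Hence
\begin{equation}\label{pos}
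\RR'\ge\tfrac14\RR\quad\text{for large }N .
\end{equation}
Since $\Sigma\ge-\Id$, property (d) bounds the mean of $\sigma|\bV|^2+|\Sigma|$ over each root. In particular $\sigma\bV\to0$ in $C_tL^1_x$. Using (d) once more, the spatial integral of $\sigma\bV\otimes\bV+\Sigma$ against any uniformly continuous function tends to zero, uniformly in $t$. It follows that $\bff$ satisfies \eqref{force}. By \eqref{mix} it also follows that $\int(\vr'|\bu'|^2+\tr\RR')\to\int(\vr|\bu|^2+\tr\RR)$ uniformly in $t$. So the total energies converge uniformly. Finally, \eqref{mix}, (e) and \eqref{chart} give
\[
\iint\vr'|\bu'|^2-\iint\vr|\bu|^2+o(1)=\sum_{\rm charts}\iint\sigma|\FF\bV|^2\ge\frac{c_*}4\sum_{\rm charts}\int_I\int_{\mathcal O}|\FF|^2\ge\frac{c_*}{16}\iint\tr\RR .
\]

\emph{Step 4: removal of the force.} Lift each $\Psi$ to $\R^3$ and put
\[
\xi(t)=-\Big(\int\vr\Big)^{-1}\sum_{\rm charts}\int(\sigma-\sigma_0)\Psi\dd y .
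\]
This function vanishes near $t=0$ and $t=T$. We have $(\int\vr)\dot\xi=-\int(\vr'\bu'-\vr\bu)$, hence $(\int\vr)\ddot\xi=-\int\bff$ and $\xi\to0$ in $C^2([0,T])$. The field $-(\bff+\vr'\ddot\xi)$ has mean zero and satisfies \eqref{force}. Let $\mathbb G$ be given by Lemma~\ref{lem:force} for this field, with $\delta\Id\le\RR/8$. Define $(\vr_N,\bu_N,\RR_N)$ by evaluating $(\vr',\bu'+\dot\xi,\RR'+\mathbb G)$ at $(t,x-\xi(t))$. The translation creates the force $\vr_N\ddot\xi$, so \eqref{sub} now holds exactly. By \eqref{pos}, $\RR_N$ is positive definite. The limits in Step 3 are not affected.
\end{proof}

\subsection{The Baire argument}
The total momentum of $(\bar\vr,\bar\bu)$ is constant, so its residual in the momentum equation has mean zero. Solving the Lam\'e system and adding a large multiple of $\Id$, we complete this pair to a subsolution. Let $\Lambda$ exceed the maximum of its total energy.

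Let $X_0$ be the set of pairs $(\vr,\bu)$ which agree with $(\bar\vr,\bar\bu)$ near $t=0$ and $t=T$ and belong to a subsolution with $\max\mathscr H<\Lambda$. Let $X$ be its closure in $C([0,T];L^\gamma\times H^1)$. By Fatou's lemma, every element of $X$ satisfies $\E(t)+\int_0^t\Ds\le\Lambda$ for all $t$, and the functional
\[
\mathcal J(\vr,\bu)=\int_0^T\Big(\Lambda-\E(t)-\int_0^t\Ds\Big)\dd t\in[0,T\Lambda]
\]
is upper semicontinuous on $X$. By Baire's theorem, its points of continuity are dense.

Let $(\vr,\bu)\in X_0$. Adding $\frac13(\Lambda-\mathscr H(t))\Id$ to $\RR$ keeps $\max\mathscr H<\Lambda$ and ensures $\iint\tr\RR\ge\mathcal J(\vr,\bu)$. By Proposition~\ref{prop:pert}, $(\vr,\bu)$ is then the limit of a sequence in $X_0$ along which
\[
\limsup\mathcal J\le\Big(1-\frac{c_*}{32}\Big)\mathcal J(\vr,\bu).
\]
A diagonal argument shows that $\mathcal J$ vanishes at each of its points of continuity. This is \eqref{eneq}.

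Let $(\vr,\bu)$ be such a point, and let $(\vr_n,\bu_n)\in X_0$ converge to it. Then $\iint\tr\RR_n\le2\mathcal J(\vr_n,\bu_n)\to0$ and $\iint\vr_n|\bu_n|^2\to\iint\vr|\bu|^2$. Together with convergence in measure, this gives $\sqrt{\vr_n}\bu_n\to\sqrt\vr\bu$ in $L^2_{t,x}$. So we can pass to the limit in \eqref{sub} and in \eqref{ren}. Moreover, for every measurable set $E$,
\[
\|\vr\bu\|_{L^{2\gamma/(\gamma+1)}(E)}\le(2\E)^{1/2}\|\vr\|_{L^\gamma(E)}^{1/2}.
\]
By Vitali's theorem, the map $(\vr,\bu)\mapsto(\vr,\vr\bu)$ is therefore continuous from $L^\gamma\times H^1$ to $\mathcal X$ on sets of bounded energy. Thus $(\vr,\vr\bu)\in C([0,T];\mathcal X)$, and $(\vr,\bu)$ is a weak solution. Since $(\bar\vr,\bar\bu)\in X$, Theorem~\ref{thm:flex} follows. \qed

\subsection{Proof of Corollary \ref{cor}}
(a) Let $\bar\bq=\int\bq_0$. Choose a smooth $\zeta$ with $\zeta(0)=1$ and $\int_0^T|\zeta|$ small. Then
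\[
\bar\vr=\vr_0-\Div\bq_0\int_0^t\zeta,\qquad\bar\vr\bar\bu=\bar\bq+\zeta(t)(\bq_0-\bar\bq)
\]
defines a pair to which Theorem~\ref{thm:flex} applies. By \eqref{eneq} and the choice of $\Lambda$, the resulting solutions differ from $(\bar\vr,\bar\bu)$ on every time interval. As they converge to this pair, infinitely many of them are distinct on any given interval.

(b) and (c). Let $(\bar\vr,\bar\bu)$ be as in Theorem~\ref{thm:flex}. Extend its momentum smoothly to $[-\delta,T]$ with constant mean, and its density by the continuity equation. The density stays positive if $\delta$ is small. Let $z_k$ be the solutions from Theorem~\ref{thm:flex} on $[0,T]$, with constant $\Lambda$. Let $z_n^-$ be those on $[-\delta,0]$, with a constant $\Lambda^-$. Their dissipation converges to that of $\bar\bu$. We can thus take $\Lambda^-$ so large that $\Lambda^--\int_{-\delta}^0\Ds\ge\Lambda$ along $z_n^-$ for all large $n$.

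Choose $t_n\in(-1/n,0)$ at which the energy identity of $z_n^-$ holds. The solutions $z_n^-$ and $z_k$ match at $t=0$. Along their concatenation, $\E(t)+\int_{t_n}^t\Ds$ agrees almost everywhere with a non-increasing step function whose first value is $\E(t_n)$. So the concatenation is a dissipative weak solution on $[t_n,t_n+T]$, and we shift it to $[0,T]$.

Its data do not depend on $k$. They have energy at most $\Lambda^-$ and converge in $\mathcal X$ to $(\bar\vr,\bar\vr\bar\bu)(0)$ as $n\to\infty$. By the proof of (a), this limit can be any smooth pair with positive density, and infinitely many values of $k$ give distinct solutions. This proves (b).

Taking $k=n$ proves the first assertion in (c). If \eqref{est} held along this sequence, the argument of Section~\ref{s:conv} would show that $(\bar\vr,\bar\bu)$ solves the momentum equation. This is false for $\bar\bu=0$ and a non-constant $\bar\vr=\bar\vr(x)$. \qed

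\end{document}
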